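\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The Mapping Class Group and Periods of Minimal Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
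\maketitle

\begin{abstract}
We prove that a map from a closed oriented surface of genus at least $3$ to a flat torus is homotopic to infinitely many minimal immersions whenever it has rank at least $3$ on first homology. If the genus and the rank are at least $4$, the conformal types of these immersions are dense in moduli space. The periods need not form a lattice. We obtain a complete description of the periods of branched minimal surfaces in $\R^n$, which extends Haupt's theorem from $n=2$ to every dimension.
\end{abstract}

\section{Introduction}

Minimal surfaces in Euclidean space are built from holomorphic $1$-forms, and the main difficulty in constructing them is to control the periods of these forms. Let $S$ be a closed oriented surface of genus $g\ge 2$, and write $H=H_1(S,\R)$ and $H_\Z=H_1(S,\Z)$. A map $f:\widetilde S\to\R^n$ on the universal cover has \emph{periods} $p$, where $p:H\to\R^n$ is linear, if
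\[
f(\gamma x)=f(x)+p([\gamma])\qquad\text{for all }\gamma\in\pi_1(S).
\]
Call $p$ \emph{realizable} if some non-constant map with periods $p$ is conformal and harmonic for some complex structure on $S$. Such a map is a branched minimal immersion. We study the \emph{period problem}: which $p$ are realizable? When $p(H_\Z)$ lies in a lattice $\Lambda$, this asks which homotopy classes of maps from $S$ to the flat torus $\R^n/\Lambda$ contain a minimal surface.

For $n=2$ the problem concerns a single abelian differential, and Haupt solved it in 1920 \cite{Haupt}. Kapovich gave another proof using the dynamics of $\Sp(2g,\Z)$ \cite{Kapovich}. In higher dimensions, the existence theorems of Sacks--Uhlenbeck and Schoen--Yau \cite{SU,SY} do not apply, because every separating curve on $S$ becomes contractible in a torus. Meeks showed that every flat $3$-torus contains infinitely many embedded minimal surfaces of genus $3$ \cite{Meeks}, and Traizet proved the same in every genus $g\ge3$ \cite{Traizet}. These surfaces are null-homologous. Nagano and Smyth related minimal surfaces in tori to Jacobians \cite{NS}. Pirola and Arezzo--Pirola obtained existence and density results for periodic minimal surfaces from the derivative of the period map \cite{Pirola,AP}, Arezzo and Micallef constructed examples by deforming holomorphic curves \cite{AM}, and Ejiri studied the corresponding variational problem on Teichm\"uller space \cite{Ejiri}. To our knowledge, the problem with both the lattice and the homotopy class prescribed has remained open, even for $n=3$.

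Our main theorem says that there is no obstruction once the genus and the rank are at least $3$.

\begin{theorem}\label{thm: main}
Let $g\ge3$, and let $p:H\to\R^n$ be a linear map of rank at least $3$. Then there is a sequence of unbranched minimal immersions $\widetilde S\to\R^n$ with periods $p$ whose induced metrics on $S$ have areas tending to infinity.
\end{theorem}

In particular, for $n\ge 3$, every flat $n$-torus contains infinitely many immersed minimal surfaces of each genus $g\ge\max\{3,n/2\}$ that generate its first homology. The bound $g\ge n/2$ is clearly necessary. With one more dimension, we can also prescribe the conformal type up to an arbitrarily small error.

\begin{theorem}\label{thm: dense}
Let $g\ge4$, and let $p:H\to\R^n$ have rank at least $4$. Then the conformal types of the unbranched minimal immersions with periods $p$ form a dense subset of the moduli space $\M_g$.
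\end{theorem}

The cases left out of Theorem \ref{thm: main} reduce to classical results, so the period problem has a complete answer. To state it, let $\omega$ be the intersection form on $H$. If $p$ has rank $2$, let $p_1,p_2\in H^1(S,\R)$ be its components in an orthonormal basis of $p(H)$, and set $\vol(p)=|\int_S p_1\smile p_2|$. If $p$ is injective, define $A\in\End(H)$ by $\omega(x,y)=\langle pAx,py\rangle$, and set $J_p=A(-A^2)^{-1/2}$. Then $(H/H_\Z,J_p,\omega)$ is a principally polarized abelian variety.

\begin{corollary}\label{cor: list}
A linear map $p:H\to\R^n$ is realizable if and only if one of the following holds.
\begin{enumerate}[(i)]
\item $g\ge3$ and $\rank p\ge3$.
\item $g=2$, $\rank p=4$, and $(H/H_\Z,J_p,\omega)$ is not a polarized product of elliptic curves.
\item $\rank p=2$, $\vol(p)>0$, and if $p(H_\Z)$ is a lattice in $p(H)$, then $\vol(p)$ is at least twice its covolume.
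\end{enumerate}
\end{corollary}

Theorem \ref{thm: main} rests on one example in each genus. Call $p$ \emph{isotropic} if the cup products of its components all vanish. We construct a minimal surface in $\R^3$ whose periods $p_0$ are isotropic and whose only Jacobi fields come from translations. It persists under every small change of its periods, including changes that increase the rank. We then show that any $p$ of rank at least $3$ can be brought arbitrarily close to $p_0$ by a change of marking and a similarity of $\R^n$. This holds even when the orbit of $p$ under the mapping class group is discrete.

Meeks already combined an openness statement for periods with a density argument \cite{Meeks}. The density statement that we need, Proposition \ref{prop: moving}, is a version for isotropic frames of the minimality of $\Sp(2g,\Z)$ on $\PP(H^1(S,\R))$. Bobb, Farre, and Smillie \cite{BFS} use that minimality in the same way, to carry an arbitrary class into an open cone.

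\subsection*{AI disclosure}
The arguments and the text of this paper were produced by an AI system.

\section{Deforming minimal surfaces}

\subsection{Holomorphic forms}

We begin with the standard description of minimal surfaces by holomorphic forms; see \cite{Meeks,NS}.

Let $\T$ be the Teichm\"uller space of $S$. For $X\in\T$, with canonical bundle $K$, the map $\phi\mapsto[\re\phi]$ is a real linear isomorphism from $H^0(X,K)$ to $H^1(S,\R)=H^*$. Hence $p=(p_1,\dots,p_n)$ determines holomorphic forms $\phi_1,\dots,\phi_n$ on $X$ with $[\re\phi_i]=p_i$. Up to translation, the only harmonic map with periods $p$ is
\[
f=\re\int(\phi_1,\dots,\phi_n).
\]
It pulls the Euclidean metric back to
\begin{equation}\label{eqn: metric}
\frac12\sum_i|\phi_i|^2+\frac12\re\Phi(X,p),\qquad\text{where }\Phi(X,p)=\sum_i\phi_i^2\in H^0(X,K^2).
\end{equation}
We call $(X,p)$ a \emph{solution} if $\Phi(X,p)=0$, so that $f$ is conformal. A solution is \emph{unbranched} if the $\phi_i$ have no common zero, so that $f$ is a minimal immersion.

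Give $H^0(X,K)$ the Hermitian product $\langle\phi,\psi\rangle=\frac i2\int_S\phi\wedge\overline\psi$. The area of a solution is $\frac12\sum_i\|\phi_i\|^2$. We also have
\begin{equation}\label{eqn: cup}
\int_S\re\phi\wedge\re\psi=\im\langle\phi,\psi\rangle.
\end{equation}
Consequently, if $\phi_1,\dots,\phi_n$ are non-zero and pairwise orthogonal, then $p$ is surjective and isotropic.

\subsection{Regular solutions}

The spaces $H^0(X,K)$ and $H^0(X,K^2)$ form holomorphic vector bundles over $\T$, and the second has rank $3g-3=\dim_\C\T$. Periods of holomorphic sections of the first bundle vary holomorphically. It follows that $\Phi(\cdot,p)$ is a real analytic section of the second bundle. It depends on $p$ only through the tensor
\[
Q_p=\sum_i p_i\otimes p_i\in\Sym^2H^*,
\]
and it is linear in $Q_p$.

We call a solution $(X,p)$ \emph{regular} if it is unbranched and the derivative
\[
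D_X\Phi(\cdot,p):T_X\T\to H^0(X,K^2)
\]
is invertible. This real linear map is well defined because the section vanishes at $X$.

\begin{lemma}\label{lem: open}
Let $(X,p_0)$ be a regular solution with $p_0:H\to\R^m$, and let $j:\R^m\to\R^n$ be a linear isometric embedding. If $p^{(k)}\to jp_0$, then for large $k$ there are unbranched solutions $(X_k,p^{(k)})$ with $X_k\to X$. Their areas converge to the area of $(X,p_0)$.
\end{lemma}

\begin{proof}
We have $Q_{jp_0}=Q_{p_0}$, and the forms attached to $jp_0$ span the same space as those attached to $p_0$. So $(X,jp_0)$ is regular, and the implicit function theorem provides the $X_k$. The forms $\phi_i$ vary continuously with the complex structure and the periods. Hence they have no common zero for large $k$, and the areas converge.
\end{proof}

\subsection{Jacobi fields}

Consider an unbranched solution in $\R^3$. Its unit normal descends to a map $N:S\to\mathbb S^2$, which is a meromorphic function $G$ after stereographic projection. Let $\mu$ be the pullback by $G$ of the area form of the unit sphere. A \emph{Jacobi function} is a solution on $S$ of $\Delta u+|dN|^2u=0$. Equivalently,
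\begin{equation}\label{eqn: jacobi}
\int_S\langle du,dv\rangle=2\int_S uv\,d\mu\qquad\text{for all }v\in C^\infty(S).
\end{equation}
The left side is conformally invariant, so this equation makes sense for any compact Riemann surface with a meromorphic function. The components of $N$ are Jacobi functions, and they are linearly independent when $G$ is non-constant.

The relation between Jacobi functions and regularity is known (compare \cite{Ejiri}). We include the short argument for the implication we use.

\begin{lemma}\label{lem: jacobi}
Let $(X,p)$ be an unbranched solution in $\R^3$. If every Jacobi function has the form $\langle a,N\rangle$ with $a\in\R^3$, then $(X,p)$ is regular.
\end{lemma}

\begin{proof}
Let $\xi$ lie in the kernel of $D_X\Phi(\cdot,p)$. Choose a smooth path of metrics $h_t$ on $S$ whose conformal classes $X_t$ satisfy $X_0=X$ and $\dot X_0=\xi$. Let $f_t$ be the $h_t$-harmonic map with periods $p$, normalized at a base point. It depends smoothly on $t$, and it is an immersion for small $t$. Let $\sigma_t$ be its induced metric.

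Since $\Phi(X_t,p)=O(t^2)$, equation \eqref{eqn: metric} gives
\begin{equation}\label{eqn: first order}
\sigma_t=e_th_t+O(t^2)
\end{equation}
in the smooth topology, for positive functions $e_t$. Harmonicity is conformally invariant, so $\Delta_{\sigma_t}f_t=O(t^2)$. In other words, the mean curvature of $f_t$ vanishes to first order at $t=0$.

The periods do not depend on $t$, so $v=\partial_tf_t|_{t=0}$ descends to $S$. By the previous paragraph, $\langle v,N\rangle$ is a Jacobi function. It therefore equals $\langle a,N\rangle$ for some $a$, and $v=a+df_0(V)$ for a vector field $V$ on $S$. Thus $\dot\sigma_0$ is the Lie derivative of $\sigma_0$ along $V$, which represents zero in $T_X\T$. By \eqref{eqn: first order} it also represents $\xi$. Hence $\xi=0$, and $D_X\Phi(\cdot,p)$ is invertible by dimension count.
\end{proof}

\section{Regular solutions with isotropic periods}

To apply Lemma \ref{lem: open} we need regular solutions, and in \S\ref{sec: moving} we will need their periods to be isotropic. They do not have to be discrete, which lets us use a rotational symmetry of order $g$. The first two subsections produce one such solution in $\R^3$. The third deduces from it a large supply of them in $\R^4$. Throughout this section, $g\ge3$ and $d=g-1$.

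\subsection{Cyclic covers of a torus}\label{subsec: example}

We use Weierstrass data made from fractional powers of theta functions, as in \cite{FW}. For $0<s<1$, let $E_s=\C^*/s^\Z$ and
\[
\theta_s(z)=(1-z)\prod_{k\ge1}(1-s^kz)(1-s^k/z).
\]
This function has simple zeros exactly at $s^\Z$, and it satisfies $\theta_s(sz)=\theta_s(1/z)=-\theta_s(z)/z$. Put $\zeta=e^{2\pi i/d}$, which is a point of order exactly $d\ge2$ in $E_s$, and define
\[
F_s(z)=\left(\frac{\theta_s(z/\zeta)}{\theta_s(z)}\right)^{d}.
\]
The identities for $\theta_s$ give
\begin{equation}\label{eqn: symmetry}
F_s(sz)=F_s(z)\qquad\text{and}\qquad F_s(\zeta/z)=1/F_s(z).
\end{equation}
So $F_s$ is a meromorphic function on $E_s$ with divisor $d[\zeta]-d[1]$.

Let $Y_s$ be the compact Riemann surface defined by
\[
G^g=F_s(z).
\]
Since $g$ and $d$ are coprime, $Y_s\to E_s$ is a connected cyclic cover of degree $g$. It is totally ramified at one point $P_0$ over $\zeta$ and one point $P_\infty$ over $1$, and it is unramified elsewhere. By the Riemann--Hurwitz formula, $Y_s$ has genus $g$. We give it an arbitrary marking by $S$.

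Let $\eta$ be the pullback of $dz/z$ to $Y_s$. The divisors of $G$ and $\eta$ are
\begin{equation}\label{eqn: divisors}
(G)=d\,P_0-d\,P_\infty\qquad\text{and}\qquad(\eta)=d\,P_0+d\,P_\infty.
\end{equation}
Hence $\alpha=G^{-1}\eta$ and $\beta=G\eta$ are holomorphic and have no common zero. Set
\begin{equation}\label{eqn: data}
\phi_1=\frac{\alpha-\beta}2,\qquad\phi_2=\frac{i(\alpha+\beta)}2,\qquad\phi_3=\eta.
\end{equation}
Then $\sum_i\phi_i^2=\eta^2-\alpha\beta=0$. These forms define an unbranched solution $(Y_s,p_s)$ in $\R^3$ with Gauss map $G$.

\begin{lemma}\label{lem: isotropic}
The forms \eqref{eqn: data} are non-zero and pairwise orthogonal. In particular, $p_s:H\to\R^3$ is surjective and isotropic.
\end{lemma}

\begin{proof}
The deck transformation $G\mapsto e^{2\pi i/g}G$ acts unitarily on holomorphic forms. It multiplies $\alpha$, $\beta$, and $\eta$ by $e^{-2\pi i/g}$, $e^{2\pi i/g}$, and $1$. These numbers are distinct because $g\ge3$, so the three forms are orthogonal. By \eqref{eqn: symmetry}, the map $(z,G)\mapsto(\zeta/z,1/G)$ is an automorphism of $Y_s$. It pulls $\alpha$ back to $-\beta$, so $\|\alpha\|=\|\beta\|$. Therefore $\alpha-\beta$ is orthogonal to $\alpha+\beta$. The last assertion follows from \eqref{eqn: cup}.
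\end{proof}

\subsection{Pinching the torus}

As $s\to0$, the Gauss map of $Y_s$ degenerates to $w\mapsto w^d$ on the sphere. The Jacobi functions of this limit are well known \cite{MR}, and we recall the computation.

\begin{lemma}\label{lem: sphere}
For the function $G(w)=w^d$ on $\PP^1$, the space of Jacobi functions has dimension $3$.
\end{lemma}

\begin{proof}
In the coordinates $w=e^{t+i\vartheta}$, the equation reads
\[
u_{tt}+u_{\vartheta\vartheta}+\frac{2d^2}{\cosh^2(d\cdot t)}\,u=0.
\]
The $k$-th Fourier coefficient of $u$ in $\vartheta$ is a bounded function $v$ of $\tau=d\cdot t$, and
\[
v''+\left(\frac2{\cosh^2\tau}-\nu^2\right)v=0,\qquad\nu=\frac{|k|}d.
\]
One solution is $v_\nu=e^{\nu\tau}(\nu-\tanh\tau)$. The independent solution $v_\nu\int v_\nu^{-2}$ is unbounded as $\tau\to-\infty$, so $v$ is a multiple of $v_\nu$. But $v_\nu$ is bounded as $\tau\to+\infty$ only for $\nu=0$ and $\nu=1$. Only the modes $k=0,\pm d$ can occur, and they account for the three components of $N$.
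\end{proof}

\begin{proposition}\label{prop: example}
For all sufficiently small $s$, the solution $(Y_s,p_s)$ is regular.
\end{proposition}

\begin{proof}
Write $\mu_s$ for the measure $\mu$ on $Y_s$. Its total mass is $4\pi d$, because $G$ has degree $d$. By Lemma \ref{lem: jacobi}, it suffices to show that the space of Jacobi functions has dimension at most $3$ for small $s$. Suppose instead that, along a sequence $s\to0$, there are Jacobi functions $u_{s,1},\dots,u_{s,4}$ that are orthonormal in $L^2(\mu_s)$. By \eqref{eqn: jacobi}, each has Dirichlet integral $2$.

\begin{claim}\label{clm: L4}
The integrals $\int u_{s,i}^4\,d\mu_s$ are bounded independently of $s$.
\end{claim}

\begin{proof}[Proof of the claim]
Let $u=u_{s,i}$. Away from the branch values of $G$, define a function on the round sphere by
\[
U(x)=\Big(\sum_{G(y)=x}u(y)^2\Big)^{1/2}.
\]
It is bounded, and it is locally Lipschitz off a finite set. The Cauchy--Schwarz inequality gives $|dU|^2(x)\le\sum_{G(y)=x}|du|^2(y)$, where the norms on the right use the pullback of the round metric. So $U\in W^{1,2}(\mathbb S^2)$, with $\int U^2=1$ and $\int|dU|^2\le2$. The Sobolev inequality on $\mathbb S^2$ bounds $\int U^4$, and $\int u^4\,d\mu_s\le\int U^4$.
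\end{proof}

We next identify the limit surface. Let $Y_0=\PP^1$, with coordinate $w$. Define a rational function $z(w)$ by
\[
w^g=\frac{1-z/\zeta}{1-z},
\]
and let $\mu_0$ be the measure associated to $w^d$. Let $Z\subset Y_0$ be the finite set where $w$ or $z(w)$ belongs to $\{0,\infty\}$. Put $F_0(z)=\big((1-z/\zeta)/(1-z)\big)^d$.

Fix a compact annulus in $\C^*$ centered at the origin. For small $s$ it embeds in $E_s$. On this annulus $F_s/F_0\to1$ uniformly, so $F_s/F_0$ has a holomorphic $g$-th root $r_s\to1$. Consider the map
\[
w\mapsto(z,G)=\big(z(w),\,r_s(z(w))\,w^d\big).
\]
It takes values in $Y_s$, and it is injective off $Z$ because $w=w^g/w^d$. Thus any compact set $\Omega\subset Y_0\setminus Z$ has a neighborhood that embeds holomorphically in $Y_s$ for small $s$. Under these embeddings $G\to w^d$ and $\mu_s\to\mu_0$ smoothly.

By interior elliptic estimates, after passing to a subsequence, each $u_{s,i}$ converges smoothly on compact subsets of $Y_0\setminus Z$. The limit $u_i$ solves the Jacobi equation of $w^d$ there and has Dirichlet integral at most $2$. Points have zero capacity, so $u_i$ lies in $W^{1,2}(Y_0)$ and solves the equation weakly on all of $Y_0$. By elliptic regularity it is a Jacobi function on $Y_0$.

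Since $\mu_0$ also has total mass $4\pi d$, we have $\mu_s(Y_s\setminus\Omega)\to\mu_0(Y_0\setminus\Omega)$, and this limit is arbitrarily small for large $\Omega$. Claim \ref{clm: L4} gives
\[
\int_{Y_s\setminus\Omega}u_{s,i}^2\,d\mu_s\le C\,\mu_s(Y_s\setminus\Omega)^{1/2}
\]
with $C$ independent of $s$ and $\Omega$. Hence $u_1,\dots,u_4$ are orthonormal in $L^2(\mu_0)$. This contradicts Lemma \ref{lem: sphere}.
\end{proof}

\subsection{Quadrics of rank four}

This subsection is needed only for Theorem \ref{thm: dense}. We first explain how a quadratic relation among holomorphic forms produces a solution with isotropic periods.

Let $X\in\T$, and let $q\in\Sym^2H^0(X,K)$ be a symmetric tensor of rank $r$. By the Takagi factorization of a complex symmetric matrix, we can write
\[
q=\sum_{i=1}^r\phi_i\otimes\phi_i
\]
with $\phi_1,\dots,\phi_r$ non-zero and pairwise orthogonal. The map $p^q=([\re\phi_i])_i:H\to\R^r$ is surjective and isotropic. If $q$ lies in the kernel of the multiplication map $\Sym^2H^0(X,K)\to H^0(X,K^2)$, then $(X,p^q)$ is a solution.

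\begin{lemma}\label{lem: takagi}
The tensor $Q_{p^q}$ depends only on $(X,q)$, and it does so continuously. It varies real analytically in real analytic families in which $q$ has constant rank.
\end{lemma}

\begin{proof}
The Gram--Schmidt process gives a local real analytic orthonormal frame $e_1,\dots,e_g$ of the bundle of holomorphic forms. Write $\phi_i=\sum_aB_{ai}e_a$. The matrix of $q$ is $M=BB^T$, and $B^*B$ is real by orthogonality. Therefore
\[
MM^*=B\,\overline{B^*B}\,B^*=(BB^*)^2,
\]
so $BB^*=(MM^*)^{1/2}$. Identifying forms with their cohomology classes, we obtain
\[
Q_{p^q}=\frac12\re\sum_{a,b}\Big(M_{ab}\,e_a\otimes e_b+\big((MM^*)^{1/2}\big)_{ab}\,e_a\otimes\overline{e_b}\Big).
\]
The square root of a positive semidefinite matrix is continuous. When the rank is constant, it is given locally by a Cauchy integral over a fixed contour around the non-zero eigenvalues, and so it is real analytic.
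\end{proof}

Assume now that $g\ge4$. Let $\mathcal H$ be the Hurwitz space of connected, simply branched covers $G:X\to\PP^1$ of degree $d=g-1$ and genus $g$. We use the following standard results.
\begin{enumerate}[(a)]
\item The space $\mathcal H$ is a connected complex manifold carrying a universal family \cite{Fulton}.
\item Since $d\ge(g+2)/2$, the map $\mathcal H\to\M_g$ has dense image \cite{AC}.
\item For $X$ in a dense Zariski open subset of $\M_g$, the multiplication map $H^0(L)\otimes H^0(KL^{-1})\to H^0(K)$ is injective for every line bundle $L$ on $X$ \cite{Gieseker}.
\end{enumerate}

\begin{proposition}\label{prop: many}
Let $g\ge4$. The surfaces $X$ that occur in a regular solution $(X,p_0)$ with $p_0:H\to\R^4$ surjective and isotropic have dense image in $\M_g$.
\end{proposition}

\begin{proof}
For a cover $G:X\to\PP^1$ of degree $d$, put $L=G^*\mathcal O(1)$. The Riemann--Roch theorem gives $h^0(KL^{-1})=h^0(L)\ge2$. Call the cover \emph{admissible} if $h^0(L)=2$ and $KL^{-1}$ has no base point. This is an open condition in holomorphic families, and in a family of admissible covers the spaces $H^0(L)$ and $H^0(KL^{-1})$ form vector bundles.

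For an admissible cover, choose bases $a_1,a_2$ of $H^0(L)$ and $b_1,b_2$ of $H^0(KL^{-1})$, and let
\begin{equation}\label{eqn: quadric}
q=(a_1b_2)\odot(a_2b_1)-(a_1b_1)\odot(a_2b_2),
\end{equation}
where $x\odot y=\frac12(x\otimes y+y\otimes x)$. This tensor lies in the kernel of multiplication. Changing the bases multiplies it by a non-zero scalar, and every non-zero scalar arises in this way.

Fix $s$ as in Proposition \ref{prop: example}.

\begin{claim}\label{clm: admissible}
The cover $G:Y_s\to\PP^1$ is admissible, and for suitable bases we may take $p^q=p_s$.
\end{claim}

\begin{proof}[Proof of the claim]
Here $L=\mathcal O(d\,P_\infty)$, and $KL^{-1}\cong L$ by \eqref{eqn: divisors}. So $KL^{-1}$ has no base point. The space $H^0(L)$ is spanned by eigenfunctions of the deck group of $Y_s\to E_s$. Let $\psi$ be a non-constant one, with a pole of order $m\le d$ at $P_\infty$. Its zero set is invariant and has fewer than $g$ points, so it is $\{P_0\}$. Then $\psi^g$ descends to a function on $E_s$ with divisor $m[\zeta]-m[1]$. Since $\zeta$ has order $d$, Abel's theorem forces $m=d$, and $\psi$ is a multiple of $G$. Thus $h^0(L)=2$.

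Taking $(a_1,a_2)=(1,G)$ and $(b_1,b_2)=(\alpha,\eta)$ gives $q=\eta\odot\eta-\alpha\odot\beta=\sum_i\phi_i\otimes\phi_i$, with the $\phi_i$ as in \eqref{eqn: data}. These forms are orthogonal by Lemma \ref{lem: isotropic}.
\end{proof}

Let $\mathcal H'\subset\mathcal H$ be the set of admissible covers, and let $\mathcal E'\to\mathcal H'$ be the $\C^*$-bundle of tensors \eqref{eqn: quadric}. Let $\mathcal R\subset\mathcal E'$ be the set where $D_X\Phi(\cdot,p^q)$ is invertible. This condition does not depend on the marking of $X$, and it is open by Lemma \ref{lem: takagi}.

The set $\mathcal R$ is non-empty. Indeed, perturb the local normal forms $w\mapsto w^e$ of $G:Y_s\to\PP^1$ at its ramification points to nearby polynomials, and reglue. This gives a holomorphic family of covers through $(Y_s,G)$ whose general member is simply branched. By Claim \ref{clm: admissible}, nearby members are admissible, and the tensor $q$ in the claim extends continuously to them. By Proposition \ref{prop: example} and Lemma \ref{lem: takagi}, the derivative stays invertible.

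The set $\mathcal H'$ is obtained from $\mathcal H$ by removing first the analytic subset where $h^0(L)>2$, and then the analytic subset where $KL^{-1}$ has a base point. It is non-empty, so by (a) it is connected and dense. Let $\mathcal H''\subset\mathcal H'$ be the set where the four forms $a_ib_j$ are linearly independent. Its complement is analytic, and it is non-empty by (b) and (c). Hence the restriction $\mathcal E''$ of $\mathcal E'$ to $\mathcal H''$ is connected and dense in $\mathcal E'$. In particular, it meets $\mathcal R$.

On $\mathcal E''$ the tensor $q$ has constant rank $4$. By Lemma \ref{lem: takagi}, the complement of $\mathcal R$ in $\mathcal E''$ is locally the zero set of a real analytic function, namely the determinant of $D_X\Phi(\cdot,p^q)$. Since $\mathcal E''$ is connected and meets $\mathcal R$, the set $\mathcal R\cap\mathcal E''$ is dense in $\mathcal E''$. At each of its points, the forms $\phi_1,\dots,\phi_4$ span the same space as the $a_ib_j$, so they have no common zero. Thus $(X,p^q)$ is regular, and (b) finishes the proof.
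\end{proof}

\section{Changing the marking}\label{sec: moving}

Let $\Gamma\cong\Sp(2g,\Z)$ be the group of automorphisms of $(H_\Z,\omega)$. Every element of $\Gamma$ is induced by an orientation-preserving diffeomorphism of $S$. In this section we show that, up to similarities, the $\Gamma$-orbit of $p$ accumulates at every isotropic map of rank at most $\rank p$. Orthogonal complements in $H$ are taken with respect to $\omega$.

Let $\mathcal C$ be the closure of $\R_{>0}\cdot\Gamma$ in $\End(H)$. It is closed under composition and under positive scaling. An \emph{isotropic frame} is a linearly independent tuple $v=(v_1,\dots,v_m)$ in $H$ with all $\omega(v_i,v_j)=0$. To such a frame we attach the endomorphism
\[
N_v(x)=\sum_{i=1}^m\omega(x,v_i)\,v_i.
\]

\begin{lemma}\label{lem: twists}
For every isotropic frame $v$, we have $N_v\in\mathcal C$.
\end{lemma}

\begin{proof}
If the $v_i$ are integral, the transvections $x\mapsto x+\omega(x,v_i)v_i$ belong to $\Gamma$, and the product of their $k$-th powers is $I+kN_v$. Dividing by $k$ and letting $k\to\infty$ gives $N_v\in\mathcal C$. Since $N_{cv}=c^2N_v$, the same holds for rational frames.

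Rational isotropic frames are dense among all isotropic frames. To see this, approximate the vectors one at a time: once rational $v_1',\dots,v_j'$ have been chosen close enough to $v_1,\dots,v_j$, their orthogonal complement is a rational subspace that passes close to $v_{j+1}$. The lemma follows because $\mathcal C$ is closed.
\end{proof}

\begin{lemma}\label{lem: transverse}
Let $m\le g$, and let $V_1,V_2\subset H$ be subspaces of codimension $m$. There is an isotropic subspace $W$ of dimension $m$ with $W\cap V_1=W\cap V_2=0$.
\end{lemma}

\begin{proof}
Let $\mathcal V=\{V_1,V_2,V_1^\perp,V_2^\perp\}$. Each member of $\mathcal V$ has dimension at least $m$. Starting from $W_0=0$, we construct isotropic subspaces $W_j$ of dimension $j\le m$ that meet every member of $\mathcal V$ trivially.

Suppose we have $W_j$ with $j<m$, and let $V\in\mathcal V$. The space $(V+W_j)^\perp=V^\perp\cap W_j^\perp$ has dimension at least $m-j>0$. It meets $W_j$ trivially, since $V^\perp\in\mathcal V$. So it is not contained in $W_j$, which means that $W_j^\perp$ is not contained in $V+W_j$. We can therefore choose $w\in W_j^\perp$ outside all four spaces $V+W_j$, and set $W_{j+1}=W_j+\R w$.
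\end{proof}

\begin{proposition}\label{prop: moving}
Let $1\le m\le g$, let $p_0:H\to\R^m$ be surjective and isotropic, and let $p:H\to\R^n$ have rank at least $m$. Then there are $\gamma_k\in\Gamma$, positive numbers $t_k\to0$, and a linear isometric embedding $j:\R^m\to\R^n$ such that
\[
t_k\,p\circ\gamma_k\to j\circ p_0.
\]
\end{proposition}

\begin{proof}
By Poincar\'e duality, $p_0(x)=(\omega(x,u_1),\dots,\omega(x,u_m))$ for an isotropic frame $u$. Apply Lemma \ref{lem: transverse} to $\ker p_0$ and to a subspace of codimension $m$ containing $\ker p$. We get an isotropic subspace $W$ of dimension $m$ on which both $p_0$ and $p$ are injective.

Choose a basis $w_1,\dots,w_m$ of $W$ such that $p(w_1),\dots,p(w_m)$ are orthonormal. The matrix $C$ with entries $C_{il}=\omega(u_l,w_i)$ is invertible, because $p_0$ is injective on $W$. Put
\[
D=(CC^T)^{-1/4}\qquad\text{and}\qquad v_a=\sum_iD_{ia}w_i.
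\]
Then $v$ is an isotropic frame. For $x\in H$ we have $\omega(N_ux,w_i)=(Cp_0(x))_i$, and therefore
\[
p(N_vN_ux)=\sum_i\big(DD^TC\,p_0(x)\big)_i\;p(w_i).
\]
The matrix $DD^TC=(CC^T)^{-1/2}C$ is orthogonal. Hence $pN_vN_u=jp_0$ for a linear isometric embedding $j$.

By Lemma \ref{lem: twists}, $N_vN_u\in\mathcal C$, so there are $t_k>0$ and $\gamma_k\in\Gamma$ with $t_k\gamma_k\to N_vN_u$. The limit has rank $m<2g$, so $t_k^{2g}=\det(t_k\gamma_k)\to0$.
\end{proof}

\section{Proofs of Theorems \ref{thm: main} and \ref{thm: dense}}

Let $(X,p_0)$ be a regular solution with $p_0:H\to\R^m$ surjective and isotropic, and let $a>0$ be its area. Let $p:H\to\R^n$ have rank at least $m$. Take $t_k$ and $\gamma_k$ from Proposition \ref{prop: moving}. For large $k$, Lemma \ref{lem: open} gives unbranched minimal immersions $f_k$ with periods $t_k\,p\gamma_k$, conformal structures $X_k\to X$, and areas tending to $a$.

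Choose an orientation-preserving diffeomorphism $\psi_k$ of $S$ that induces $\gamma_k^{-1}$, and lift it to $\widetilde\psi_k$ on $\widetilde S$. Then
\[
t_k^{-1}\,f_k\circ\widetilde\psi_k
\]
is an unbranched minimal immersion with periods exactly $p$. Its area is $(a+o(1))/t_k^2$, which tends to infinity. Its conformal type is the image of $X_k$ in $\M_g$, which tends to the image of $X$.

For $g\ge3$, Lemma \ref{lem: isotropic} and Proposition \ref{prop: example} provide such a pair $(X,p_0)$ with $m=3$. This proves Theorem \ref{thm: main}. For $g\ge4$, Proposition \ref{prop: many} provides such pairs with $m=4$ for a dense set of points of $\M_g$. This proves Theorem \ref{thm: dense}. \qed

\begin{remark}
The bound on the rank in Theorem \ref{thm: dense} cannot be lowered. For an unbranched solution of rank $3$, the forms $\phi_i$ map $X$ onto a conic, so the Gauss map gives a line bundle $L$ with $L^2\cong K$ and $h^0(L)\ge2$. By (c), such surfaces $X$ lie in a proper subvariety of $\M_g$.
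\end{remark}

\begin{proof}[Proof of Corollary \ref{cor: list}]
A harmonic function with zero periods is constant, so we may assume that $p$ is surjective. If $\rank p\le1$, every conformal harmonic map with periods $p$ is constant.

Suppose $\rank p=2$. The equation $(\phi_1+i\phi_2)(\phi_1-i\phi_2)=0$ says that $f$ is a holomorphic or anti-holomorphic map to $\C$. So $p$ is realizable exactly when one of the classes $p_1\pm ip_2$ is represented by a holomorphic form for some complex structure. Haupt's theorem \cite{Haupt,Kapovich} states that a non-zero class $\chi\in H^1(S,\C)$ is represented in this way if and only if $\int_S\re\chi\smile\im\chi$ is positive and, when $\chi(H_\Z)$ is a lattice, at least twice its covolume. This is condition (iii).

If $\rank p\ge3$ and $g\ge3$, then Theorem \ref{thm: main} applies.

It remains to treat $g=2$ and $\rank p\ge3$. In genus $2$ the multiplication map $\Sym^2H^0(X,K)\to H^0(X,K^2)$ is injective. So $(X,p)$ is a solution exactly when the tensor $\sum_i\phi_i\otimes\phi_i$ vanishes. Let $J_X$ be the complex structure of the Jacobian on $H$, for which the $\phi_i$ are complex linear functionals. We have
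\[
|p(x)|^2=\frac12\sum_i|\phi_i(x)|^2+\frac12\re\sum_i\phi_i(x)^2.
\]
The first sum is preserved by $J_X$ and the second changes sign. Hence $(X,p)$ is a solution exactly when $J_X$ preserves the quadratic form $|p|^2$. In that case $\ker p$ is a complex subspace, which excludes rank $3$.

In rank $4$, a solution requires $J_X$ to preserve both $|p|^2$ and $\omega$, so $J_X$ commutes with the operator $A$ from the introduction. The Riemann relation $\omega(x,J_Xx)>0$ then says that $-J_XA$ is symmetric and positive. Its square is $-A^2$, so $J_X=J_p$. Conversely, $J_p$ preserves $|p|^2$. Thus $p$ is realizable exactly when $(H/H_\Z,J_p,\omega)$ is the Jacobian of a smooth curve; here we use again that every element of $\Gamma$ is induced by a diffeomorphism. A principally polarized abelian surface is the Jacobian of a smooth curve if and only if it is not a polarized product of elliptic curves \cite{Weil}. This is condition (ii).
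\end{proof}

\end{document}
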